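\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Sk}{\mathrm{Sk}}\newcommand{\Hk}{\mathrm{Hk}}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cl}{\mathrm{cl}}\newcommand{\Mg}{\mathrm{Mg}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\tr}{\mathrm{tr}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bB}{\mathbf B}\newcommand{\bP}{\mathbf P}
\newcommand{\bd}{\mathbf d}\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
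\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Evaluation on Surfaces and Skein Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend \textit{annular evaluation} to every oriented surface with boundary, and use it to construct a canonical basis of the $\gl_N$ and $\fsl_N$ skein algebras for all $N$. The basis is invariant under the mapping class group, it contains every essential simple closed curve colored by an irreducible representation, and every web expands positively in it. Our main result is that its \textit{structure constants are positive}. For the annulus, it is the Schur basis. The proof realizes the basis by parabolic character sheaves, lifts the skein product to a functor, and shows that this functor is exact for the perverse t-structure.
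\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The skein algebra of the annulus is a ring of symmetric functions, and so has a preferred basis. Annular evaluation \cite{QR,QRS} gives a categorical reason for this. Every complex of annular webs simplifies to one built from concentric circles, and Gorsky and Wedrich \cite{GW} deduced that the indecomposable summands of annular webs are the Schur functors of a single circle. The Schur basis is positive in two ways: every web expands positively in it, and so does every product of two basis elements.

Conjectures of Fock--Goncharov \cite{FG} and D.~Thurston \cite{Th} predict bases with positive structure constants on other surfaces. For $\fsl_2$ such bases are now known \cite{Th,Qu,MQ}, and they are built from multicurves. In higher rank there is no comparable starting point. For $\fsl_3$ the non-elliptic webs form a basis \cite{SW}, but already in a disk it differs from the dual canonical basis \cite{KK}. One is left to ask whether the $\gl_N$ skein algebra of a surface has a Schur basis.

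We show that it does, for every $N$ and every surface with nonempty boundary. The idea is to treat such a surface as a generalized braid closure, in which the strands return from the top of the braid to the bottom along several bands instead of one. The annular category is then replaced by a category of sheaves on the stack of vector spaces with two filtrations whose graded pieces are identified.

\subsection{Canonical bases for skein algebras}

Let $\Sigma$ be a compact, connected, oriented surface with $\partial\Sigma\neq\emptyset$. Let $\Sk_N(\Sigma)$ be the $\Q(q)$-vector space spanned by $\gl_N$ webs embedded in $\Sigma$, modulo isotopy and the local web relations. We normalize these as in \cite{QRS}, so that a contractible $k$-labeled circle equals ${N\brack k}$. Let $\cL\subset\Sk_N(\Sigma)$ be the $\Z[q,q^{-1}]$-span of the webs. The \textit{bar involution} fixes all webs and inverts $q$. There is also a bilinear pairing $\langle\ ,\ \rangle$, recalled in Section~\ref{sec:pairing}, that depends only on $\Sigma$.

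\begin{theorem}\label{thm:basis}
There is a unique $\Z[q,q^{-1}]$-basis $\bB$ of $\cL$ such that
\begin{enumerate}
\item every element of $\bB$ is bar-invariant,
\item $\langle b,b'\rangle\in\delta_{b,b'}+q\Q[[q]]$ for all $b,b'\in\bB$, and
\item every web is an $\N[q,q^{-1}]$-linear combination of elements of $\bB$.
\end{enumerate}
This basis is permuted by the mapping class group, and by multiplication with $N$-labeled curves. It contains every non-contractible simple closed curve colored by an irreducible representation of $U_q(\gl_N)$.
\end{theorem}

To multiply, set $t=-q$ and adjoin a root $t^{1/N}$. The product of two webs is obtained by drawing the first over the second and resolving the crossings. If $C$ denotes the web that merges two upward $1$-labeled strands and splits them again, the two crossings of such strands are
\begin{equation}\label{eq:crossing}
t^{-1/N}(C+t)\qquad\text{and}\qquad t^{1/N}(C+t^{-1}).
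\end{equation}
These formulae are positive in $t$, while the relations that simplify the resulting webs are positive in $q=-t$. A product therefore has terms of both signs. Our main result is that, in the basis $\bB$, the negative terms always cancel.

\begin{theorem}\label{thm:main}
For all $b,b'\in\bB$, the product $b\cdot b'$ is an $\N[t^{1/N},t^{-1/N}]$-linear combination of elements of $\bB$.
\end{theorem}

The $N$-labeled curves are central, and setting them equal to $1$ gives the $\fsl_N$ skein algebra. Up to sign conventions this is the algebra of \cite{Si}. For $N=2$ it is the Kauffman bracket skein algebra, with $A=t^{1/2}$. Passing to orbits in $\bB$, we obtain the following.

\begin{corollary}\label{cor:sl}
The $\fsl_N$ skein algebra of $\Sigma$ has a mapping class group invariant basis with positive structure constants, in which every web expands positively.
\end{corollary}

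To our knowledge, these results are new for $N\geq3$. The closest earlier work is that of Queffelec--Wedrich \cite{QW} and Queffelec \cite{Qu}, who categorify the $\gl_2$ skein module by foams and deduce positivity for $N=2$. A different source of positivity is the theta basis of a cluster variety \cite{GHKK,GS,DM}. This applies to moduli of \textit{framed} local systems, whose coordinate rings are larger than the skein algebra. For $\fsl_2$ it gives the bracelets basis \cite{MQ}, in which curves carry sums over Weyl orbits rather than irreducible characters. Relations between skein algebras and Hall algebras, in the spirit of our product functor, appear in \cite{Ha}.

\begin{remark}
We do not treat closed surfaces, and we do not compare our categories with foam categories on $\Sigma$. Nor do we address the finer question of whether annular webs expand positively in concentric circles \cite[Conjecture 3.4]{QRS}, which is related to the Stanley--Stembridge theorem; see \cite{Hi,OY}.
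\end{remark}

\subsection{The categorification, and an outline of the paper}

Section~\ref{sec:basics} fixes conventions for webs and Hecke algebras.

In Section~\ref{sec:webs} we define the pairing, and show that every web becomes braid-like after multiplication by $N$-labeled curves. This reduces us to a twisted cocenter of the Hecke algebra, which does not depend on $N$.

In Section~\ref{sec:sheaves} we categorify this cocenter using Lusztig's parabolic character sheaves \cite{Lu2}. We show that the simple sheaves span the same lattice as the webs, which is our version of annular evaluation, and deduce Theorem~\ref{thm:basis}. The characterization of a basis by bar-invariance and almost orthonormality is due to Kashiwara and Lusztig \cite[\S14.2]{Lu1}.

In Section~\ref{sec:product} we categorify the product and prove Theorem~\ref{thm:main}. Two known consequences of Artin vanishing enter. The first is the perversity of a convolution of standard and costandard sheaves, as in \cite{AB}. The second is the semi-exactness of the character functor after twisting by a long intertwiner, as in \cite{BFO,CY}. The point is that the two layers of a product can be pushed past each other along the bands. This presents the product as a closure with a positive crossing on every band, and also as a closure with a negative crossing on every band. Each presentation gives one half of exactness.

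Section~\ref{sec:examples} contains examples.

\section{Background and conventions}\label{sec:basics}

\subsection{Webs}

The pivotal category of $\gl_N$ webs is equivalent to the full subcategory of $U_q(\gl_N)$-modules on tensor products of the exterior powers $\Lambda^k$ and their duals \cite{CKM,QS}. By semisimplicity, the closure trace gives a perfect pairing $\Tr(gf)$ between $\Hom(X,X')$ and $\Hom(X',X)$. The web relations are preserved by $q\mapsto q^{-1}$. They are also preserved by the linear map $W\mapsto W^*$ that reflects a web and reverses its orientation.

The formulae \eqref{eq:crossing} define a rescaling of the usual braiding. The crossings of a $k$-labeled and an $l$-labeled strand are
\[
t^{\mp kl/N}\sum_{j=0}^{\min(k,l)}t^{\pm j}\,W_j,
\]
where $W_j$ is a ladder web with an edge labeled $k+l-j$; see \cite[\S3.2]{QRS}. If $k=N$, only the term $j=l$ survives. Thus an $N$-labeled strand passing over or under another strand gives the same single web, with coefficient $1$. Since $\Lambda^N$ is also invertible of dimension $1$, an $N$-labeled multicurve depends only on its class $c\in H_1(\Sigma)$. We denote it by $D_c$. The elements $D_c$ are central, they satisfy $D_cD_{c'}=D_{c+c'}$, and multiplication by $D_c$ takes webs to webs.

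\subsection{Hecke algebras}

The Hecke algebra $\cH_d$ over $\Q(q)$ is generated by the webs $C_i$ on $d$ upward $1$-labeled strands. Put $H_i=C_i-q=C_i+t$, and let $H_w$ and $C_w$ be the standard and Kazhdan--Lusztig bases \cite{KL}. Let $\tau(H_w)=\delta_{w,e}$ and $\|h\|^2=\tau(hh^*)$. The $H_w$ are orthonormal, and $\tau(C_xC_y^*)\in\delta_{x,y}+q\Z[q]$. We index the blocks and irreducible characters $\chi^\mu$ of $\cH_d$ by the highest weights $\mu\vdash d$ matched with them under Schur--Weyl duality. We use three standard facts.

\begin{enumerate}
\item[(H1)] The map from $\cH_d$ to endomorphisms of $(\Lambda^1)^{\otimes d}$ is onto. Its kernel $J$ is the sum of the blocks with $\ell(\mu)>N$, and is spanned by a subset of the $C_w$.

\item[(H2)] The normalized closure trace $\tr_N=q^{d(N-1)}\Tr$ equals $\sum_\mu\delta^N_\mu\chi^\mu$, where
\[
\delta^N_\mu=q^{2n(\mu)}\prod_{x\in\mu}\frac{1-q^{2(N+c(x))}}{1-q^{2h(x)}}.
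\]
Here $c$ and $h$ are content and hook length, and $n(\mu)=\sum\binom{k}{2}$, summed over the column lengths $k$ of $\mu$. As $N\to\infty$, this trace converges $q$-adically to $\tr_\infty=(1-q^2)^{-d}\tau$.

\item[(H3)] For a composition $\bk$ of $d$, let $e_\bk\in\cH_d$ be the idempotent projecting onto $\bigotimes_j\Lambda^{k_j}$, and let $[\bk]!=\prod_j[k_j]!$. The space $e_\bk\cH_de_{\mathbf l}$ is spanned by the $C_w$ with $w$ maximal in its double coset. Each such $C_w$ arises from a morphism $c_w\colon\mathbf l\to\bk$ by exploding the ends into $1$-labeled strands. The $c_w$ form a basis of the $\Z[q,q^{-1}]$-span of upward webs (with unrestricted labels), and each upward web is an $\N[q,q^{-1}]$-linear combination of them \cite{Wi}.
\end{enumerate}

\subsection{Almost orthonormal bases}

Order the field $\Q((q))$ so that $q$ is a positive infinitesimal. The symbol $\epsilon$ stands for an unspecified infinitesimal, that is, an element of $q\Q[[q]]$. A basis is \textit{almost orthonormal} if its Gram matrix differs from the identity by infinitesimals. A vector is \textit{infinitesimal} if its squared norm is.

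\begin{lemma}\label{lem:dist}
Let $E$ have a finite almost orthonormal basis, and let $E'$ be spanned by a subset of it. Then the form on $E$ is positive definite, and for $x=\sum m_bb$ we have
\[
\operatorname{dist}(x,E')^2=(1+\epsilon)\sum_{b\notin E'}m_b^2 .
\]
Suppose that the $m_b$ are bar-invariant elements of $\Z[q,q^{-1}]$. If this quantity is infinitesimal, then $x\in E'$. If it is at most $1+\epsilon$, then at most one $m_b$ with $b\notin E'$ is nonzero, and that one equals $\pm1$.
\end{lemma}

\begin{proof}
The first claim holds because $\|\sum m_bb\|^2=(1+\epsilon)\sum m_b^2$. For the rest, a nonzero bar-invariant Laurent polynomial with integer coefficients is either a nonzero integer or has a pole at $q=0$.
\end{proof}

\section{Webs on surfaces}\label{sec:webs}

\subsection{The pairing}\label{sec:pairing}

The following is a version of the inner product familiar from string-net models; compare \cite{Ki}. An \textit{arc system} is a finite set of disjoint, properly embedded arcs that cuts $\Sigma$ into disks. Let $W$ and $W'$ be webs transverse to an arc system. Along each arc they determine objects $X$ and $X'$, and we choose dual bases $\{f_j\}$ of $\Hom(X,X')$ and $\{g_j\}$ of $\Hom(X',X)$. Double each disk to a sphere, with $W$ on one hemisphere and $(W')^*$ on the other. Each arc appears twice on the equators. Insert $f_j$ at one copy and $g_j$ at the other, evaluate the resulting closed webs, and multiply over the spheres. The sum of these products over all indices is $\langle W,W'\rangle$.

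\begin{lemma}\label{lem:pairing}
This defines a bilinear form on $\Sk_N(\Sigma)$ that is independent of the arc system. Webs in different homology classes are orthogonal, and $\langle D_cx,D_cy\rangle=\langle x,y\rangle$.
\end{lemma}

\begin{proof}
Local relations may be applied inside the disks. Moving part of a web across an arc has no effect, since $\sum f_j\otimes g_j$ is natural in $X$ and $X'$. Now add an arc that cuts one disk in two. The two halves of the old sphere are morphisms $u\colon X'\to X$ and $u'\colon X\to X'$, and
\[
\sum_j\Tr(uf_j)\Tr(g_ju')=\Tr(uu'),
\]
so the form is unchanged. Any two arc systems are related by isotopy and by adding and deleting arcs \cite{Hat}.

If $W$ and $W'$ are not homologous, then $\Hom(X,X')=0$ for some arc. Finally, tensoring with $\Lambda^N$ or its dual preserves dual bases. Multiplying both webs by $D_c$ therefore only overlays $N$-labeled circles on the spheres, and these evaluate to $1$.
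\end{proof}

\subsection{Braid-like webs}

There is nothing to prove for the disk. Any other $\Sigma$ is a square together with a nonempty set $I$ of bands, each running from the top edge to the bottom edge. The bands are attached along the top in an order $\alpha$, and along the bottom in an order $\beta$. For example, we get genus $g$ if $\beta$ differs from $\alpha$ by $g$ disjoint adjacent transpositions. Fix such a presentation.

A web is \textit{braid-like} if it points upward in the square, and crosses the bands in parallel strands that run from the top edge to the bottom edge. We call these directions \textit{forward}. The \textit{degree} $\bd\in\N^I$ of such a web records its total label on each band, and is its class in $H_1(\Sigma)=\Z^I$.

\begin{lemma}\label{lem:straight}
For every web $W$ there is a $c\in\N^I$ such that $D_cW$ is equal to a braid-like web.
\end{lemma}

\begin{proof}
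Isotope $W$ so that it crosses the bands in parallel strands, and so that its vertices lie in the square with all three edges pointing upward. The part of $W$ that points backward then consists of closed circles and of segments, each running from a local maximum to a local minimum. Alongside each of these, draw a forward $N$-labeled companion strand, and close it up to a forward immersed curve.

The module $\Lambda^N\otimes(\Lambda^k)^*\cong\Lambda^{N-k}$ is simple, and the corresponding digon evaluates to ${k\brack k}=1$. Hence a backward $k$-labeled strand and its companion can be zipped into a forward $(N-k)$-labeled strand, with coefficient $1$. The companion may enter and leave on either side, because its crossing with the $k$-labeled strand is itself such a zip. Let it enter outside the minimum and leave outside the maximum. These extrema then become an upward split and an upward merge. In the resulting diagram all strands point forward and every crossing involves an $N$-labeled strand, so it is a single braid-like web.
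\end{proof}

\subsection{A twisted cocenter}

Fix $\bd$, and let $d=\sum d_i$. The algebra $\cH_\bd=\bigotimes_i\cH_{d_i}$ embeds in $\cH_d$ in two ways, $x\mapsto x'$ and $x\mapsto x''$, using the orders $\alpha$ and $\beta$. Set
\[
\cS_\bd=\cH_d\big/\operatorname{span}\{x'h-hx''\mid x\in\cH_\bd,\ h\in\cH_d\},
\]
and write $\wh h$ for the class of $h$. Closing up along the bands gives a map $\cS_\bd\to\Sk_N(\Sigma)$ that commutes with the bar involutions. A braid-like web with labels $\bk$ on the bands defines the element $\wh h/[\bk]!$ of $\cS_\bd$, where $h$ is obtained by exploding the ends. In particular, $\wh c_w=\wh C_w/[\bk]!$.

The blocks of $\cH_\bd$ are indexed by tuples $\lambda=(\lambda_i\vdash d_i)$, which we order by dominance in each entry. Let $e_{ST}$ be matrix units in the block $\lambda$, and put $\delta^N_\lambda=\prod_i\delta^N_{\lambda_i}$. Using one arc across each band, (H1) and (H2) show that the pairing pulls back to
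\begin{equation}\label{eq:formN}
\langle\wh h,\wh g\rangle_N=\sum_{\ell(\mu)\leq N}\ \sum_\lambda\frac{\delta^N_\mu}{\delta^N_\lambda}\sum_{S,T}\chi^\mu\big(e'_{ST}\,h\,e''_{TS}\,g^*\big),
\end{equation}
where $\lambda$ runs over the constituents of the restriction of $\mu$. Letting $N\to\infty$, we obtain a form on $\cS_\bd$ that can also be written using the dual bases $H_u$ and $H_{u^{-1}}$ for $\tau$:
\begin{equation}\label{eq:forminf}
\langle\wh h,\wh g\rangle_\infty=\sum_{u\in\prod\mathfrak S_{d_i}}\tau\big(H'_u\,h\,H''_{u^{-1}}\,g^*\big).
\end{equation}
Norms on $\cS_\bd$ will always refer to \eqref{eq:forminf}.

The central idempotents of $\cH_d$ and $\cH_\bd$ give a decomposition $\cS_\bd=\bigoplus\cS^{\mu,\lambda}$, which is orthogonal for all of these forms. Let $\cI$ be the sum of the terms with $\ell(\mu)>N$, that is, the image of $J$.

\begin{lemma}\label{lem:compare}
The form $\langle\ ,\ \rangle_\infty$ is nondegenerate. On each $\cS^{\mu,\lambda}$ with $\ell(\mu)\leq N$ we have $\langle\ ,\ \rangle_N=(1+\epsilon)\langle\ ,\ \rangle_\infty$. The kernel of $\cS_\bd\to\Sk_N(\Sigma)$ is $\cI$.
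\end{lemma}

\begin{proof}
If $\wh h$ is in the radical, then $\sum_{S,T}e'_{ST}he''_{TS}=0$ for each $\lambda$. The class of this sum is a nonzero multiple of the $\lambda$-component of $\wh h$, so $\wh h=0$. The second claim follows from \eqref{eq:formN} and (H2). The kernel contains $\cI$ by (H1), and is no larger because $\langle\ ,\ \rangle_N$ is nondegenerate on the remaining summands.
\end{proof}

\section{Sheaves and evaluation}\label{sec:sheaves}

\subsection{The category of a surface}

We use mixed $\ell$-adic complexes over a finite field, which we enlarge freely. All of our stacks are quotients of varieties by connected linear groups, and we push forward between them only along representable maps. The results of \cite{BBD} therefore apply; see \cite{Su}. Write $\langle m\rangle=[m](m/2)$. For a smooth map $g$ of relative dimension $m$, the functor $g^\dagger=g^*\langle m\rangle$ is t-exact.

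The \textit{class} of a mixed complex is
\begin{equation}\label{eq:class}
[\cK]=\sum_{i,w,\cA}(-1)^i\,t^{-w}\,\big[\gr^W_w\,{}^p\!H^i(\cK):\cA\big]\cdot\cA,
\end{equation}
where $\cA$ runs over geometric isomorphism classes of simple perverse sheaves. It is additive in triangles, and $[\cK\langle1\rangle]=q[\cK]$. After a field extension, a pure perverse sheaf is an iterated extension of twists of geometrically simple ones. Hence pullbacks, pushforwards and tensor products act $\Z[q,q^{-1}]$-linearly on classes. Note that a pure complex of weight $0$ has coefficients in $\N[q,q^{-1}]$, while a mixed perverse sheaf has coefficients in $\N[t,t^{-1}]$.

Let $\Hk$ be the stack of $d$-dimensional vector spaces with two complete flags. As usual \cite{KL}, classes of complexes on $\Hk$ are elements of $\cH_d$, and convolution gives the product. The simple, standard and costandard sheaves have classes $[\IC_w]=C_w$, $[\Delta_w]=H_w$ and $[\nabla_w]=H_{w^{-1}}^{-1}$.

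An \textit{$\alpha$-flag} in a $d$-dimensional space $V$ is a filtration $F$ indexed by $(I,\alpha)$, with $\dim\gr_i^F=d_i$. Let $Z=Z_\bd(\alpha,\beta)$ be the stack of tuples
\[
(V,F,F',\phi),\qquad F\text{ an $\alpha$-flag},\quad F'\text{ a $\beta$-flag},\quad\phi_i\colon\gr_i^F\xrightarrow{\ \cong\ }\gr_i^{F'} .
\]
For the annulus, this is $GL_d$ modulo conjugation. Let $\tilde Z$ classify in addition a complete flag in each $\gr^F_i$. These flags refine $F$, and their images under $\phi$ refine $F'$. We thus have maps
\[
\Hk\xleftarrow{\ a\ }\tilde Z\xrightarrow{\ p\ }Z .
\]
The map $p$ is a flag bundle. The map $a$ is smooth, with fibers isomorphic to a Borel subgroup $B_L$ of $L=\prod GL_{d_i}$. The \textit{closure} functor is $\cl=p_*a^\dagger$.

By the decomposition theorem, each $\cl(\IC_w)$ is geometrically a sum of shifted simple perverse sheaves. Let $\bP$ be the finite set of those that occur, each normalized to have weight $0$. These are parabolic character sheaves in the sense of \cite{Lu2}. Let $\cD(Z)$ be the category of mixed complexes whose perverse constituents all lie in $\bP$. Geometrically, it is the thick subcategory generated by the image of $\cl$.

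\begin{proposition}\label{prop:embed}
The $\Q(q)$-vector space with basis $\bP$ carries a $\Q((q))$-valued symmetric form for which $\bP$ is almost orthonormal, and $\wh C_w\mapsto[\cl(\IC_w)]$ embeds $\cS_\bd$ in it isometrically. Under this embedding, every $\wh c_w$ has bar-invariant coefficients in $\N[q,q^{-1}]$.
\end{proposition}

\begin{proof}
We begin with the coefficients. If $C_w$ is obtained by exploding strands with labels $\bk$ on the bands, then $a^\dagger\IC_w$ is pulled back from a pure perverse sheaf on the bundle of partial flags of type $\bk$ over $Z$. Thus $[\cl(\IC_w)]/[\bk]!$ is the class of the pushforward of that sheaf along a projective map. Its coefficients lie in $\N[q,q^{-1}]$ by the decomposition theorem, and are bar-invariant by relative hard Lefschetz.

For $\cA,\cB\in\bP$, let $(\cA,\cB)$ be the class of $R\Gamma_c(Z,\cA\otimes\mathbb D\cB)$. Its $i$-th cohomology is dual to $\mathrm{Ext}^{-i}(\cA,\cB)$, and has weights at most $i$. Hence $(\cA,\cB)\in\delta_{\cA,\cB}+q\Z[[q]]$. We extend this bilinearly and symmetrize.

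The complex $\cl(\IC_w)$ is self-dual and has bar-invariant multiplicities, so its class is fixed by the linear map $\cA\mapsto\mathbb D\cA$. The pairing of $\cl(\IC_x)$ and $\cl(\IC_y)$ is therefore the class of $R\Gamma_c(Z,\cl(\IC_x)\otimes\cl(\IC_y))$. By the trace formula, we may compute this by counting points over $\mathbb F_r$, with $q=-r^{-1/2}$.

On $\Hk$, the count for a pair of complexes with classes $h$ and $g$ is $(1-q^2)^{-d}\tau(hg^*)$. Stratify $\tilde Z\times_Z\tilde Z$ by the relative position $u\in\prod\mathfrak S_{d_i}$ of the two systems of flags. A point of the stratum $u$ consists of two refinements of $F$ in position $u$, two refinements of $F'$ in position $u$, and a $\phi$ that matches them. There are $(r-1)^dr^{\dim B_L-d-\ell(u)}$ choices of $\phi$. Together with the factor $q^{2\dim B_L}$ from the shifts, this contributes $(1-q^2)^dq^{2\ell(u)}$. Summing over flags in position $u$, with weight $q^{\ell(u)}$, is convolution with $H_u$. The stratum thus contributes $\tau(H'_uC_xH''_{u^{-1}}C_y^*)$, and the total is \eqref{eq:forminf}.

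The elements $x'h-hx''$ now map to vectors of norm zero, which vanish by Lemma~\ref{lem:dist}. The induced map on $\cS_\bd$ is injective by Lemma~\ref{lem:compare}.
\end{proof}

\subsection{Evaluation}

On the annulus, the next result specializes to the fact that webs and Schur functions span the same lattice.

\begin{theorem}\label{thm:eval}
The set $\bP$ is a bar-invariant basis of the $\Z[q,q^{-1}]$-span of the braid-like webs in $\cS_\bd$. For every $N$, the subspace $\cI$ is spanned by a subset of $\bP$.
\end{theorem}

\begin{proof}
Webs have integral coefficients in $\bP$, by (H3) and Proposition~\ref{prop:embed}. Let $\cS^{\leq\lambda}$ and $\cS^{<\lambda}$ be the sums of the $\cS^{\mu,\kappa}$ with $\kappa\leq\lambda$ and $\kappa<\lambda$. We show by induction on $\lambda$ that $\cS^{\leq\lambda}$ is spanned by elements of $\bP$, that these are bar-invariant integral combinations of webs, and that each of them either lies in $\cI$ or has infinitesimal $\cI$-component. For the maximal $\lambda$ this gives the theorem, since elements of the second kind have almost orthonormal projections to $\cI^\perp$, and so are independent modulo $\cI$.

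Let $\bk$ list the column lengths of the partitions $\lambda_i$, and let $e=e_\bk\in\cH_\bd$. This idempotent is nonzero in exactly the blocks $\kappa\leq\lambda$, and its component $f$ in the block $\lambda$ is a primitive self-adjoint idempotent. Hence $\cS^{\leq\lambda}$ is spanned by the $\wh c_w$ with $C_w\in e'\cH_de''$.

Let $h\in e'\cH_de''$, and choose matrix units with $e_{11}=f$. By \eqref{eq:formN} with $N=\infty$, the $\lambda$-component of $\wh h/[\bk]!$ has squared norm
\begin{equation}\label{eq:key}
\frac{\tr_\infty(f'hf''h^*)}{\delta^\infty_\lambda\,([\bk]!)^2}=(1+\epsilon)\,\|f'hf''\|^2\ \leq\ (1+\epsilon)\,\|h\|^2 .
\end{equation}
The equality holds because $\delta_\lambda^\infty=(1+\epsilon)q^{2n}$ and $[\bk]!=(1+\epsilon)q^{-n}$, where $n=\sum\binom{k_j}2$. The inequality holds because $h\mapsto f'hf''$ is an orthogonal projection.

Taking $h=C_w$, we find that $\operatorname{dist}(\wh c_w,\cS^{<\lambda})^2\leq1+\epsilon$. By induction, $\cS^{<\lambda}$ is spanned by elements of $\bP$. Lemma~\ref{lem:dist} and Proposition~\ref{prop:embed} now show that either $\wh c_w\in\cS^{<\lambda}$, or
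\begin{equation}\label{eq:triangular}
\wh c_w=b+\sum_{b'\in\bP\cap\cS^{<\lambda}}m_{b'}\,b'
\end{equation}
for a single new $b\in\bP$, with bar-invariant $m_{b'}\in\N[q,q^{-1}]$. By (H3) and induction, $b$ is a bar-invariant integral combination of webs. These elements, together with $\cS^{<\lambda}$, span $\cS^{\leq\lambda}$.

It remains to compare $b$ with $\cI$. By almost orthonormality, the projection of $b$ to $\cS^{<\lambda}$ is infinitesimal. So $b$ differs from the $\lambda$-component of $\wh c_w$ by an infinitesimal vector.

Suppose first that $C_w\notin J$. By (H1), the $J$-component $h$ of $C_w$ is infinitesimal. Applying \eqref{eq:key} to $h$ shows that the $\cI$-component of $b$ is infinitesimal.

Suppose instead that $C_w\in J$. Then $\wh c_w$ and its $\lambda$-component lie in $\cI$, so the projection of $b$ to $\cI^\perp$ is infinitesimal. By \eqref{eq:triangular}, so is the projection of $\sum_{b'\notin\cI}m_{b'}b'$. The projections of these $b'$ are almost orthonormal by induction, so their coefficients vanish by Lemma~\ref{lem:dist}. Now \eqref{eq:triangular} gives $b\in\cI$.
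\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Let $\bB^+$ consist of the nonzero images in $\Sk_N(\Sigma)$ of the elements of $\bP$, for all $\bd$. By Theorem~\ref{thm:eval} and Lemmas~\ref{lem:pairing} and~\ref{lem:compare}, it is a bar-invariant, almost orthonormal basis of the lattice $\cL^+$ spanned by braid-like webs. These webs expand positively in it, by (H3) and Proposition~\ref{prop:embed}.

Let $c\in\N^I$ and $b\in\bB^+$. Then $D_cb$ is a bar-invariant element of $\cL^+$ with squared norm $1+\epsilon$, so $D_cb\in\pm\bB^+$ by Lemma~\ref{lem:dist}. The element $b$ occurs in some braid-like web $W$. Since $D_cW$ is again a braid-like web and $D_c$ is invertible, the sign is $+$. Therefore
\[
\bB=\bigcup_{c\in\N^I}D_{-c}\,\bB^+
\]
is a directed union, and is permuted by all of the $D_c$. By Lemma~\ref{lem:straight}, it is a basis of $\cL$ satisfying (1)--(3).

By Lemma~\ref{lem:dist}, the elements of $\pm\bB$ are exactly the bar-invariant elements of $\cL$ with squared norm $1+\epsilon$. Condition (3) fixes the signs. This proves uniqueness, and hence invariance under the mapping class group.

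Finally, let $s_\lambda$ denote a non-contractible simple closed curve $\gamma$ colored by the irreducible module $V_\lambda$. It is an integer combination of webs consisting of parallel copies of $\gamma$, and so is a bar-invariant element of $\cL$. If $\gamma$ is homologically nontrivial, some arc system meets it exactly once, and $\langle s_\lambda,s_\mu\rangle=\delta_{\lambda,\mu}$. Otherwise, $\gamma$ bounds a subsurface of genus $g\geq1$. We choose the arcs so that $\gamma$ meets only $2g$ of them, and cuts off the $4g$ corners between their copies in a single disk. The corresponding sphere carries a ring of $4g$ endomorphisms of $V_\lambda\otimes V_\mu^*=\bigoplus V_\nu^{\oplus c_\nu}$. Summing over matrix units gives
\[
\langle s_\lambda,s_\mu\rangle=\sum_\nu c_\nu\,(\dim_qV_\nu)^{1-2g},
\]
which is $\delta_{\lambda,\mu}+\epsilon$ when $|\lambda|=|\mu|$. In both cases, the $s_\lambda$ of a given size are distinct elements of $\bB$, up to sign. Each occurs with positive multiplicity in a web of parallel curves, so all signs are $+$.
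\end{proof}

\section{The product is exact}\label{sec:product}

\subsection{Reordering the bands}

Let $\alpha'$ be another order on $I$. Let $Y$ classify points of $Z(\alpha,\beta)$ together with an $\alpha'$-flag $\tilde F$, such that $F$ and $\tilde F$ are split by a common decomposition $V=\bigoplus_{i\in I}V_i$. The graded pieces of $F$ and $\tilde F$ are then canonically identified, so we have maps
\[
Z(\alpha,\beta)\xleftarrow{\ \pi\ }Y\xrightarrow{\ \pi'\ }Z(\alpha',\beta).
\]
Both are affine space bundles of rank $\sum d_id_j$, summed over the pairs on which $\alpha$ and $\alpha'$ disagree. Set
\[
\Phi_!^{\alpha\to\alpha'}=\pi'_!\,\pi^\dagger,\qquad\Phi_*^{\alpha\to\alpha'}=\pi'_*\,\pi^\dagger .
\]
Define $\Psi_!^{\beta\to\beta'}$ and $\Psi_*^{\beta\to\beta'}$ in the same way, using the second flag.

Recall Artin's theorem \cite[\S4.1]{BBD}: for an affine map $f$, the functor $f_!$ preserves ${}^p\!D^{\geq0}$ and $f_*$ preserves ${}^p\!D^{\leq0}$. If $f$ is also quasi-finite, both are t-exact.

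\begin{lemma}\label{lem:reorder}
The following hold, along with their analogues for $\Psi$ and convolution on the right.
\begin{enumerate}
\item $\Phi_!$ preserves ${}^p\!D^{\geq0}$, and $\Phi_*$ preserves ${}^p\!D^{\leq0}$.
\item If no pair is reversed by both steps of $\alpha\to\alpha'\to\alpha''$, then $\Phi_!^{\alpha'\to\alpha''}\Phi_!^{\alpha\to\alpha'}\cong\Phi_!^{\alpha\to\alpha''}$, and likewise for $\Phi_*$.
\item $\Phi_!\,\cl(\cK)\cong\cl(\Delta_u*\cK)$ and $\Phi_*\,\cl(\cK)\cong\cl(\nabla_u*\cK)$, where $u\in\mathfrak S_d$ is the block permutation taking $\alpha$ to $\alpha'$.
\item On the categories $\cD$, the functor $\Phi_!^{\alpha\to\alpha'}$ is an equivalence with inverse $\Phi_*^{\alpha'\to\alpha}$, and each $\Phi$ commutes with each $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Artin's theorem. In (2), the middle flag is determined by the outer two, so the correspondences compose and we apply base change.

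For (3), let $\tilde Y$ classify points of $Y$ with a complete flag in each graded piece. It is the pullback of $\tilde Z$ along either $\pi$ or $\pi'$. Since $u$ preserves the order within each block, choosing $\tilde F$ is the same as choosing a complete flag in position $u$ relative to the refinement of $F$. So $\tilde Y$ is also the pullback, along either map $a$, of the correspondence on $\Hk$ that defines convolution with $\Delta_u$ and $\nabla_u$. As $a$ is smooth and $p$ is proper, base change gives (3). In particular, the functors preserve the categories $\cD$.

For (4), note that $\Phi_!^{\alpha\to\alpha'}$ is left adjoint to $\Phi_*^{\alpha'\to\alpha}$, and that the base change isomorphisms in (3) are compatible with units and counits. On $\Hk$, these are isomorphisms, since $\Delta_u$ and $\nabla_{u^{-1}}$ are inverse under convolution. They are therefore isomorphisms on the image of $\cl$, and so on all of $\cD$. Lastly, $\Phi_!$ commutes with $\Psi_!$ by base change, since they modify different flags. The same then holds for their inverses.
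\end{proof}

\subsection{The product functor}

Fix degrees $\mathbf a,\mathbf b\in\N^I$. Double each band $i$ into two bands $a_i$ and $b_i$, carrying the $i$-th entries of $\mathbf a$ and $\mathbf b$. If $\alpha$ is the order $1<2<\dots<n$, consider three orders on the doubled set:
\begin{align*}
\alpha_0&\colon\ a_1<a_2<\dots<a_n<b_1<b_2<\dots<b_n,\\
\alpha_1&\colon\ a_1<b_1<a_2<b_2<\dots<a_n<b_n,\\
\alpha_2&\colon\ b_1<a_1<b_2<a_2<\dots<b_n<a_n .
\end{align*}
Define $\beta_0,\beta_1,\beta_2$ from $\beta$ in the same way. Lemma~\ref{lem:reorder}(2) applies to both sequences. We build the product in three steps: place the two factors side by side, shuffle their strands, and merge the doubled bands.

Let $\iota\colon E\to Z(\alpha_0,\beta_0)$ be the closed substack on which the last $a$-steps of $F$ and $F'$ are the same subspace $V'$. Passing to $V'$ and $V/V'$ gives a smooth map $\rho\colon E\to Z_{\mathbf a}\times Z_{\mathbf b}$. For $\cA\in\cD(Z_{\mathbf a})$ and $\cB\in\cD(Z_{\mathbf b})$, set
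\[
\cG=\iota_*\rho^\dagger(\cA\boxtimes\cB),\qquad
\cG_{jk}=\Phi_!^{\alpha_0\to\alpha_j}\,\Psi_*^{\beta_0\to\beta_k}\,\cG\quad\text{for }j,k\in\{1,2\}.
\]
If $\cA=\cl(\cK)$ and $\cB=\cl(\cK')$, then base change gives $\cG\cong\cl(\cK\boxtimes\cK')$. Here $\boxtimes$ categorifies the side-by-side inclusion of Hecke algebras. It follows that $\cG$, and hence each $\cG_{jk}$, always lies in $\cD$.

Let $\check Z$ classify points of $Z_{\mathbf a+\mathbf b}(\alpha,\beta)$ together with subspaces $A_i\subset\gr^F_i$ whose dimensions are given by $\mathbf a$. As before, there are maps
\[
Z(\alpha_1,\beta_1)\xleftarrow{\ \check a\ }\check Z\xrightarrow{\ \check p\ }Z_{\mathbf a+\mathbf b}(\alpha,\beta),
\]
with $\check a$ smooth and $\check p$ proper. The functor $\Mg=\check p_*\check a^\dagger$ satisfies $\Mg\circ\cl\cong\cl$, by base change. We define
\[
\cA\star\cB=\Mg(\cG_{11})\ \in\ \cD(Z_{\mathbf a+\mathbf b}).
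\]

\begin{lemma}\label{lem:decat}
Up to a power of $t^{1/N}$ that depends only on $\mathbf a$ and $\mathbf b$, the image of $[\cA\star\cB]$ in the skein algebra is the product of the images of $[\cA]$ and $[\cB]$.
\end{lemma}

\begin{proof}
Both sides are bilinear in the classes. By Theorem~\ref{thm:eval}, we may take $\cA$ and $\cB$ to be closures of complexes with classes $x$ and $y$. Let $u$ and $v$ be the block permutations taking $\alpha_0$ to $\alpha_1$ and $\beta_0$ to $\beta_1$. By Lemma~\ref{lem:reorder}(3), $[\cA\star\cB]$ is the closure of
\begin{equation}\label{eq:product}
H_u\,(x\otimes y)\,H_v^{-1}.
\end{equation}
In this diagram the strands of $x$ pass over those of $y$ at every crossing. By \eqref{eq:crossing}, multiplying it by $t^{(\ell(v)-\ell(u))/N}$ gives $\wh x\cdot\wh y$.
\end{proof}

The functor $\Mg$ integrates over a product of Grassmannians, and is far from exact. Nevertheless, we have the following.

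\begin{theorem}\label{thm:exact}
If $\cA$ and $\cB$ are perverse, then so is $\cA\star\cB$.
\end{theorem}

\begin{proof}
We first show that every $\cG_{jk}$ is perverse. The sheaf $\cG$ is perverse, and is supported on $E$. Over $E$, the old flag $F'$ can be recovered from $F$ and the new $\beta_k$-flag. Indeed, $V'$ is a step of $F$, and $F'$ consists of the filtrations that the new flag induces on $V'$ and $V/V'$. The restriction of $\pi'$ to $\pi^{-1}(E)$ is thus quasi-finite as well as affine, so $\Psi_*\cG$ is perverse. In the same way, $\Phi_!\cG$ is perverse. By Lemma~\ref{lem:reorder},
\[
\cG_{jk}=\Phi_!(\Psi_*\cG)\in{}^p\!D^{\geq0}\qquad\text{and}\qquad\cG_{jk}\cong\Psi_*(\Phi_!\cG)\in{}^p\!D^{\leq0}.
\]

Next, parts (2) and (4) of Lemma~\ref{lem:reorder} give $\cG_{21}\cong\Phi_!^{\alpha_1\to\alpha_2}\cG_{11}$ and $\cG_{12}\cong\Psi_*^{\beta_1\to\beta_2}\cG_{11}$. Inverting these functors, we obtain two descriptions of the product:
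\begin{equation}\label{eq:two}
\Mg\circ\Phi_*^{\alpha_2\to\alpha_1}(\cG_{21})\ \cong\ \cA\star\cB\ \cong\ \Mg\circ\Psi_!^{\beta_2\to\beta_1}(\cG_{12}).
\end{equation}

Consider the composite correspondence on the left. Given a point of $\check Z$, an $\alpha_2$-flag that is split together with its $\alpha_1$-flag is the same as a complement $B_i$ to each $A_i\subset\gr_i^F$. The composite correspondence is therefore the stack $X$ of points of $Z_{\mathbf a+\mathbf b}$ together with decompositions $\gr_i^F=A_i\oplus B_i$. The projection $f\colon X\to Z_{\mathbf a+\mathbf b}$ is a bundle whose fiber is the quotient of $L$ by a Levi subgroup, so it is \textit{affine}. The projection $g\colon X\to Z(\alpha_2,\beta_1)$ is smooth. By base change and Artin's theorem,
\[
\cA\star\cB\cong f_*g^\dagger\cG_{21}\in{}^p\!D^{\leq0}.
\]
The right side of \eqref{eq:two} gives the same stack $X$, now with a smooth map $g'$ to $Z(\alpha_1,\beta_2)$. Since $\check p_*=\check p_!$, we also have
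\[
\cA\star\cB\cong f_!\,(g')^\dagger\cG_{12}\in{}^p\!D^{\geq0}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The $D_c$ are central and permute $\bB$, so we may assume that $b$ and $b'$ are the images of simple sheaves $\cA$ and $\cB$. By Theorem~\ref{thm:exact}, $\cA\star\cB$ is a mixed perverse sheaf in $\cD(Z_{\mathbf a+\mathbf b})$. By \eqref{eq:class}, its class is an $\N[t,t^{-1}]$-linear combination of elements of $\bP$. Each of these maps to an element of $\bB$ or to zero, and Lemma~\ref{lem:decat} completes the proof.
\end{proof}

\begin{remark}
The structure constants are thus graded Jordan--H\"older multiplicities. As in \cite{QRS}, the rank enters only at the last step: the sheaves in $\bP$ and their products do not depend on $N$.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{The annulus, and thin bands}

With a single band, \eqref{eq:forminf} is the Hall inner product, and $\bB$ consists of the core circle with its irreducible colorings. The functor $\star$ is parabolic induction, and the structure constants are the Littlewood--Richardson coefficients.

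At the other extreme, if every $d_i$ is at most $1$, then $\cS_\bd=\cH_d$ and $\bP$ is the Kazhdan--Lusztig basis. Our basis therefore contains both of these classical bases as special cases.

\subsection{The pair of pants}

Take two bands with $\alpha=\beta$, and let $\gamma_1$ and $\gamma_2$ be their $1$-labeled core curves. Let $\Theta=\wh C_1$, in degree $(1,1)$. In degree $(2,1)$, the defining relation of $\cS_\bd$ is $C_1h\sim hC_1$, and the elements $M=\wh C_{w_0}/[2]$ and $R=\wh C_1/[2]$ lie in $\bP$. We have $\wh{C_1C_2}=\wh{C_2C_1}=M+R$ and $\wh{C_2C_1C_2}=[2]M+\wh C_2$. By \eqref{eq:product}, the product $\Theta\cdot\gamma_1$ is the closure of $(C_2+t)\,C_1\,(C_2+t^{-1})$, which is
\[
\wh C_2+\big([2]+t+t^{-1}\big)(M+R)=\wh C_2 .
\]
This has squared norm $1+2q^2$, so it is a single element of $\bP$. The terms $[2]=-t-t^{-1}$ of the wrong sign have cancelled, as Theorem~\ref{thm:exact} requires.

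\subsection{The once-punctured torus}

Now let $\beta$ be the reverse of $\alpha$. In degree $(2,1)$ the relation is $C_1h\sim hC_2$. Put $M=\wh C_{w_0}/[2]$ and $R=\wh C_1=\wh C_2$. From \eqref{eq:forminf} we compute
\begin{gather*}
\|\wh 1\|^2=1,\qquad\|R\|^2=1+q^2,\qquad\|M\|^2=1+q^2+q^4,\\
\|\wh{C_2C_1}\|^2=2+4q^2+q^4,\qquad\langle\wh{C_2C_1},M\rangle_\infty=(1+q^2)^2 .
\end{gather*}
So the web $\wh{C_2C_1}$ decomposes, and $\bP$ consists of $\wh1$, $R$, $M$ and $b=\wh{C_2C_1}-M$. Expanding the closure of $H_2^{-1}H_1^{-1}$, we find that
\[
\Lambda^2(\gamma_1)\cdot\gamma_2=t^{2/N}\big(M+t^{-1}R\big),\qquad
\mathrm{Sym}^2(\gamma_1)\cdot\gamma_2=t^{2/N}\big(b+t^{-1}R+t^{-2}\,\wh1\,\big).
\]
For $N=2$ the web $M$ vanishes, and the second formula becomes the familiar expansion into three curves with coefficients $A^2$, $1$ and $A^{-2}$.

\end{document}
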